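# Streaming approximation schemes for Euclidean TSP and Steiner tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed dimension d and every fixed ε > 0, the length of the optimal traveling salesman tour of a subset of [Δ]^d can be (1+ε)-approximated in one pass over a stream of insertions and deletions, using polylog(Δ) bits. The same holds for the minimum Steiner tree. The best previous ratios were 2+ε and the Steiner ratio plus ε. This answers a question of Sohler and a question of Czumaj, Jiang, Krauthgamer and Veselý.

## 1. Introduction

Fix d ≥ 2. In a *dynamic geometric stream* [Ind], points of {0,…,Δ−1}^d are inserted and deleted, with multiplicities between 0 and Δ^{O(1)}. Let P be the set of points present at the end. Write TSP(P), SMT(P) and MST(P) for the lengths of its shortest tour, Steiner tree and spanning tree.

**Previous results.** Offline, TSP and SMT have approximation schemes [Aro, Mit]. In a stream, Frahling, Indyk and Sohler [FIS] (1+ε)-approximate MST(P) in poly(ε⁻¹ log Δ) space. This gives ratio 2+ε for TSP. For SMT it gives the Steiner ratio plus ε, which exceeds 2/√3 already in the plane. To my knowledge, neither ratio has been improved in polylogarithmic space.

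Sohler [Soh] asked whether any ratio below 2 is possible for planar TSP in polylogarithmic space. Czumaj, Jiang, Krauthgamer and Veselý [CJKV] extended the Steiner-ratio bound to Steiner forest. They describe (1+ε)-approximation of TSP and Steiner tree as a major outstanding question.

**New results.** Both theorems use randomized linear sketches, so they give one-pass algorithms for dynamic streams. The space bounds include the random bits and the final computation.

**Theorem 1.** TSP(P) can be (1+ε)-approximated with probability 2/3 using $(\log\Delta)^{(1/\varepsilon)^{O(1)}}$ bits. For fixed ε, the update and query times are also polylogarithmic.

**Theorem 2.** SMT(P) can be (1+ε)-approximated with probability 2/3 using $2^{O(1/\varepsilon^2)}(\log\Delta)^{O(1)}$ bits.

Theorem 2 ends with an exhaustive search, and I claim no polylogarithmic query time for it.

**Corollary 3.** The cost of a Steiner forest with κ colour classes can be (1+ε)-approximated in O(κ²) times the space of Theorem 2.

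The corollary follows from a reduction observed in [CJKV]. Keep O(κ) independent sketches per colour, with randomness shared between colours. Sums and medians estimate SMT for every union of colours. Then minimize over partitions of the colours.

**Method.** We use the Solve-and-Sketch idea that Andoni, Nikolov, Onak and Yaroslavtsev [ANOY] introduced for parallel MST and Earth-Mover Distance. They take a randomly shifted hierarchy with a large branching factor. Each piece is summarized by the cost of all its local solutions, as a function of a small interface. Their algorithms evaluate every piece, which a stream does not allow.

For TSP we construct pieces whose interface is just two vertices. Their summaries combine along paths by a sum and a maximum, so most pieces can be replaced by a sample. We then show that the recursion can be cut off at constant depth.

Other borrowed ideas are:

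- light spanners and contraction for TSP [RS, Kle], and ordered Θ-graphs [BGM];
- Jones's curve construction [Jon] and the angle stopping rule of David and Semmes [DS];
- the separation of dense regions [BGK];
- counting components to estimate tree cost [CRT, FIS].

## 2. Preliminaries

We assume that Δ is large, that Δ and 1/ε are powers of two, and that ε is below a constant depending on d. Relative error O(ε) suffices. Put L = log₂Δ + 2.

We use three kinds of bounds.

- O(·) hides constants depending only on d.
- a ≲ b means a ≤ ε^{−O(1)}b.
- O_ε(·) hides a factor $2^{\varepsilon^{-O(1)}}$.

"With high probability" means with probability 1−Δ^{−C}, for any desired constant C.

We use two published theorems.

**Jones–Okikiolu** [Jon, Oki]. Let γ ⊂ ℝ^d be a connected set of length T. For a dyadic cube Q of side ℓ(Q), let r(Q) be the least r such that γ∩3Q lies within distance r of a line. Then Σ_Q r(Q)²/ℓ(Q) = O(T).

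**Borchers–Du** [BD]. For k = 2^{1/ε}, there is a connected hypergraph on P whose edges C have at most k points and satisfy Σ_C SMT(C) ≤ (1+ε)SMT(P).

### Cells

Translate P by a uniformly random vector of {0,…,Δ−1}^d. A *cell* of level j ≥ 0 is a cube Q = 2^j z + [−½, 2^j−½)^d with z ∈ ℤ^d. Its side is ℓ(Q) = 2^j. The cells of side ℓ split a subset of P of diameter λ with probability at most dλ/ℓ.

The *mass* of a set X in Q is
$$M_X(Q)=\sum_{Q'\subseteq Q,\ Q'\cap X\neq\emptyset}\ell(Q').$$
Write M = M_P. Traversing the tree of nonempty cells shows that TSP(X∩Q) = O(M_X(Q)).

Assume |P| ≥ 2, and let R be the smallest cell containing P. A tree of length T meets O(1+T/ℓ) cells of side ℓ. Hence, with probability 0.99,
$$\ell(R)=O(\operatorname{diam}P),\qquad M(R)=O(L\cdot \mathrm{SMT}(P)).\tag{1}$$

**Lemma 4 (standard sketches).**

(a) There is a linear sketch of L^{O(1)} bits, the *payload*, with the following property. With high probability, for every nonempty cell Q, the payload of P∩Q yields a number M̃(Q) ∈ [M(Q), 2M(Q)] and the first point rep(Q) of P∩Q in one fixed total order.

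(b) Let 𝒮 be a family of cells fixed before the stream. A linear sketch of mL^{O(1)} bits lists, with high probability, all nonempty cells of 𝒮 with their payloads, provided there are at most m of them.

*Proof.* For (b), hash the cells of 𝒮 pairwise independently into O(m) buckets, and repeat O(L) times. Each bucket stores the sum of its payloads and the zeroth, first and second moments of its cell identifiers, weighted by multiplicity. A nonempty bucket holds a single cell exactly when the variance is zero. With high probability every nonempty cell is alone in some bucket. Comparing total multiplicities detects failure.

For (a), use one distinct-elements sketch per level [KNW] to obtain M̃. Order the points by an O(L)-wise independent hash value, breaking ties lexicographically. For each power of two, apply the method of (b), with m = O(L), to the points whose hash value is below it. With high probability some threshold leaves between 1 and m points, which reveals the first point. ∎

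The variance test, applied at each level, also finds R.

### Seeds

Make each cell a *seed* with probability min(1, n₀ℓ(Q)/μ), pairwise independently. We run the algorithm for all O(L) relevant powers of two μ. At the end we use the run with M̃(R) ≤ μ < 2M̃(R).

**Lemma 5.** Assume (1). Let v be a function on cells, independent of the seeds, with 0 ≤ v(Q) ≤ Nℓ(Q) and Σv(Q) = O(SMT(P)). For a suitable n₀ = O(NL/ε²), the values of v on the seeds estimate Σv(Q) within ε·SMT(P), with probability 0.99.

*Proof.* Sum v(Q)/Pr[Q is a seed] over the seeds. This is unbiased. Its variance is at most (μ/n₀)Σv(Q)²/ℓ(Q) = O(NL·SMT(P)²/n₀). ∎

## 3. Steiner tree: proof of Theorem 2

Let k = 2^{1/ε} and K = 1/ε². Let Λ be a power of two in [L/ε, 2L/ε). Choose a uniformly random residue a mod K. The *bands* are the intervals I = [r₀,r₁) = [2^i, 2^{i+K}), with i ≡ a mod K, that meet [ε, k√d Δ]. There are O(L) bands.

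The *big cells* of I have side Λr₁. Its *small cells* have side max(1, εr₀/k). Let P_I consist of the representatives of the nonempty small cells. Each point of P is within √d εr₀/k of its representative.

Let 𝒞 be a collection of subsets of a set Y, each of size at most k. Join two points of Y if they are within distance r or share a member of 𝒞. Let comp_r(Y,𝒞) be the number of components. For a nonempty big cell Q of band I, define
$$v(Q)=\min_{\mathcal C}\Big[\sum_{C\in\mathcal C}\mathrm{SMT}(C)+\int_I\big(\mathrm{comp}_r(P_I\cap Q,\mathcal C)-1\big)\,dr\Big].$$
Let V = Σv(Q), over all bands. We show that E|V − SMT(P)| = O(ε)SMT(P).

**V is not too small.** Let 𝒞 be the union of the minimizers 𝒞_Q. Completing their Steiner trees by Kruskal's algorithm gives
$$\mathrm{SMT}(P)\le\sum_{C\in\mathcal C}\mathrm{SMT}(C)+\int_0^\infty(\mathrm{comp}_r(P,\mathcal C)-1)\,dr.$$
Let n_I be the number of nonempty big cells of I. For r ∈ I, the integrand is at most Σ_Q(comp_r(P_I∩Q,𝒞_Q)−1) + (n_I−1).

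The big cells split at least n_I−1 edges of the MST. So E[r₁(n_I−1)] ≤ d·MST(P)/Λ, which sums to O(ε)MST(P) over the bands. Values r < ε contribute at most ε(|P|−1) ≤ ε·MST(P). Values above all bands contribute nothing.

**V is not too large.** Take the Borchers–Du hypergraph. For each of its edges C, put λ_C = SMT(C) and fix a minimum spanning tree T_C. This tree has length at most 2λ_C, and each of its edges has length at most λ_C.

*Use* C in band I if λ_C ∈ I and C lies in one big cell of I. Replacing its points by their representatives raises its cost by at most √d ελ_C.

Fix r ∈ I. Consider the graph on P_I formed by the used sets and by the pairs within distance r that share a big cell. It becomes connected if we add the images of the edges of T_C for all C not used in I. The image of such an edge e is already present, or is a loop, unless e is split by the big cells or |e| > r/2. So the number of edges of these two kinds bounds Σ_Q(comp_r−1).

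After integration, split edges contribute O(SMT(P)/Λ) per band in expectation. The long edges of T_C contribute at most 4λ_C over all r. They contribute at most ελ_C if C is used in a band containing [ελ_C/k, 2λ_C]. This last event fails with probability O(log(k/ε)/K + 1/Λ) = O(ε). The claim follows.

**The sketch.** A big cell contains at most N = (Λ2^K k/ε)^d = $2^{O(1/\varepsilon^2)}L^d$ small cells. Taking 𝒞 = ∅ shows v(Q) ≤ Nℓ(Q).

Use Lemma 4(b) to recover the small cells inside those big cells that are seeds. The expected number of nonempty ones is at most N(n₀+O(L)). For each seed, compute v within a factor 1+ε by exhaustive search. At most N sets are needed, and Steiner points can be restricted to a fine grid, so this takes poly(N,L) space. Markov's inequality and Lemma 5 finish the proof. ∎

## 4. A spanner built mostly by subdivision

In Sections 4–6, X is a set of integer points in a cell Q₀, and T = TSP(X). Each cell Q ⊆ Q₀ meeting X has a representative rep(Q) ∈ X∩Q. Put A = 1/ε, α = arctan ε and c = 1+√d.

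### Construction

Give the cell with index z the *colour* z mod 16A, taken coordinatewise. Process the cells meeting X by decreasing level, then by colour, then lexicographically. Start with the single vertex o = rep(Q₀), and set s(o) = ∞.

When a cell Q of side s is processed, *insert* p = rep(Q) if it is at distance at least s from all earlier inserted points. Put s(p) = s, and call Q the *home* of p.

The set N_j = {p : s(p) ≥ 2^j} is 2^j-separated, and every point of X is within c2^j of it. Also N₀ = X. Let Y(p) be the set of earlier points within As of p. It is nonempty, because N_{j+1} is present throughout level j.

We maintain a graph whose edges are oriented and carry a unit vector as a *label*. Orientations and labels are used only in the following rule. The point p *subdivides* a current edge u→v with u,v ∈ Y(p) if all of these hold:

- **(S1)** Both u→p and p→v make an angle at most α with the label.
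- **(S2)** Each y ∈ Y(p) satisfies |pz| + (1+ε)|zy| ≤ (1+ε)|py| for some z ∈ {u,v}.
- **(S3)** No earlier point y has max(|yu|,|yv|) < |uv|.

The lexicographically first such edge is replaced by u→p and p→v, which inherit its label.

If no edge qualifies, p is an *event*. We then add an edge from p to each point of Y(p), labelled by its own direction.

Let H be the final graph. All edges descending from an edge e are within angle α of one label. So at every later time, e is represented by a path of length at most |e|/cos α ≤ (1+ε)|e|. We regard earlier graphs as subgraphs of H through these paths.

**Lemma 6.** At all times, the current graph is a (1+O(ε))-spanner of its vertices.

*Proof.* Call two points x,y *close* if |xy| ≤ A·min(s(x),s(y)). We claim that a close pair is joined by a walk of length at most (1+ε)|xy|, using edges created by the time both points are present.

Induct on the later point, say x. If x is an event, xy is an edge. Otherwise take z from (S2). Either z = y, or z,y is an earlier close pair because |zy| ≤ |xy|. The claim follows from (S2). Thus close pairs always have stretch at most (1+ε)².

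Now let x,y be present during level j, with |xy| > A2^j. Let m be least with |xy| ≤ A2^{m−1}. Then 2^m < 4ε|xy|. Put x_j = x, and choose x_i ∈ N_i within c2^i of x for j < i ≤ m. Do the same for y.

Consecutive points of x_j,…,x_m,y_m,…,y_j are close or equal. Their distances sum to |xy| + O(2^m). ∎

**Lemma 7.** Σ_{events p} s(p) ≲ T.

*Proof.* Fix an optimal tour γ. For p ≠ o, write s = s(p). Let β(p) be least such that X∩Ball(p,3As) lies within β(p)s of a line.

This ball lies in 3Q, where Q is the dyadic cube of side 4As containing p. Each cube arises from O(A^d) points. The Jones–Okikiolu theorem therefore gives
$$\sum_p\beta(p)^2s(p)\lesssim T.\tag{2}$$
Put δ = ε². By (2), events with β(p) > δ contribute ≲ T.

When β(p) ≤ δ, let τ be the coordinate along the line, with τ(p) = 0. For points x,y of X in the ball, |xy| ≤ |τ(x)−τ(y)| + 2δs. If |xy| ≥ s/2, then xy makes an angle O(δ) with the line.

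We first bound the length added by subdivisions:
$$\sum_{p\text{ subdivides }uv}\big(|up|+|pv|-|uv|\big)\lesssim T.\tag{3}$$
If β(p) > δ, the term is at most 2As ≲ β(p)²s. Otherwise, (S1) forces τ(u) and τ(v) to have opposite signs, and both have absolute value at least s/2. Pythagoras then bounds the term by 8β(p)²s. So (3) follows from (2).

Now let p be an event with β(p) ≤ δ.

*Case 1: for some orientation of the line, no earlier point within 7cs of p has τ > 0.*

Every point of X is within 2cs of an earlier point. Hence τ ≤ 2cs on X∩Ball(p,5cs).

Choose a signed coordinate function φ with slope at least 1/√d along the line. Rank points by φ, breaking ties lexicographically. Let z be the highest point of X∩Ball(p,5cs). Either |pz| < s/2 or τ(z) > 0, so |pz| ≤ 3cs.

Follow γ from z in each direction, up to the first vertex at distance at least s/2 from z. Such a vertex exists because diam X ≥ s. If either last edge has length at least s, charge p to that edge. An edge e receives O(1) charges per level, and only at levels with s ≤ |e|. These charges total O(T).

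Otherwise, all visited vertices lie in Ball(p,5cs) and rank below z. Both last vertices have φ ≤ φ(z) − s/(4√d).

View γ as a circle. Let h_φ(z) be the measure of the set of y for which z is the highest vertex of a component of {φ > y} other than the whole circle. We have shown that h_φ(z) ≥ s/(4√d). Charge p to (z,φ), which receives O(h_φ(z)) in total.

Each such component ends at a crossing of height y. So Σ_z h_φ(z) is at most the variation of φ along γ, which is at most T. There are 2d choices of φ, so these charges also total O(T).

*Case 2: earlier points within 7cs of p occur on both sides.*

Among earlier points in Ball(p,3As), let u and v be the nearest to p in τ on the two sides. Then |pu|,|pv| ≤ 8cs and s ≤ |uv| ≤ 15cs. By separation, every other earlier point y satisfies
$$\max(|yu|,|yv|)\ge |uv|+s/2.$$
So a u–v path through another vertex has stretch at least 1+1/(30c). By Lemma 6, uv must be a current edge. It satisfies (S3).

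It also satisfies (S2). Indeed, if y ∈ Y(p) is on the side of v, then |pv|+|vy| ≤ |py|+4δs, while ε|pv| ≥ 8δs. The other side is symmetric.

Since p is an event, (S1) fails. Both up and pv are within angle O(δ) of uv, so uv makes an angle at least α/2 with its label. Once p is inserted, uv violates (S3) forever. Thus uv is an edge of H, and it arises in this case for only one p. Charge p to it.

Consider an edge e created by an event, and the edges f of its path in H. Let θ_f be the angle between f and its label. Then
$$\sum_f|f|(1-\cos\theta_f)=\sum_f|f|-|e|.$$
Summed over e, the right side is the sum in (3). So the charged edges have total length ≲ T. ∎

### Cores and influence

For an event p, take the graph just after its insertion and restrict it to the vertices in Ball(p,3As(p)). Let core(p) be the component containing p. Its vertices at that moment are the *marks* of p.

Let new(p) ⊆ H consist of p and the edges and inner vertices of the paths representing the edges that p created.

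By Lemma 6, any two points of Y(p) were already joined inside that ball. Hence:

$$\mathrm{core}(p)-\mathrm{new}(p)\ \text{ is connected and contains }Y(p).\tag{4}$$

By separation, p has ≲ 1 marks. As a subgraph of H, its core has length ≲ s(p) and lies in Ball(p,7As(p)). By Lemma 7, the lengths of all cores sum to ≲ T.

Say that Q′ *influences* Q if Q′ is processed earlier and |rep(Q)−rep(Q′)| ≤ 14Aℓ(Q′). The decision at Q depends only on rep(Q) and on the representatives and decisions of the cells influencing Q. If two cores meet, the earlier home influences the later one.

Cells of equal level and colour cannot influence each other. So a chain of influences contains at most (16A)^d cells per level. Summing a geometric series gives:

$$\text{if }Q'\text{ influences }Q\text{ through a chain, then }|\mathrm{rep}(Q)-\mathrm{rep}(Q')|\lesssim\ell(Q').\tag{5}$$

## 5. A formula of bounded depth

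### 5.1 Tables

Consider a connected multigraph in which each edge e has a *table* f_e : {0,1,2} → ℝ. Its *optimum* is the minimum of Σf_e(x_e) over multiplicities x that have even degrees and connect all vertices.

A connected network with two distinct terminals has its own table F. Its entries are the minimum costs under these conditions:

- F(1): all vertices are connected, and exactly the terminals have odd degree.
- F(2): all vertices are connected, and all degrees are even.
- F(0): every vertex is connected to some terminal, and all degrees are even.

We use three reductions.

1. An edge with the zero table can be contracted. To undo this, use the edge once or twice according to parity.
2. A subnetwork meeting the rest in one vertex can be removed, provided we add its optimum.
3. A subnetwork meeting the rest in two vertices can be replaced by one edge with table F. Any global solution restricts to one of the three types. Conversely, a solution of type x can replace x copies of that edge.

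Call a table *ω-tame* if f(0) ≤ f(2) and each of the changes 0→1, 1→2 and 2→1 raises it by at most ω. Suppose a path between the terminals has ω_e-tame tables. Making these changes along the path shows that F is (Σω_e)-tame.

A table is *normalized* if f(1) = 0. All entries of a normalized ω-tame table lie in [−ω,ω]. For a path of normalized tame tables,
$$F(1)=0,\qquad F(2)=\sum_e f_e(2),\qquad F(2)-F(0)=\max_e\big(f_e(2)-f_e(0)\big).\tag{6}$$

### 5.2 Making a few edges free

Let W and K be integers to be fixed in Lemma 9. Choose a mod K and ξ mod W independently and uniformly. The *stages* are the integers i > −K with i ≡ a mod K. For a stage i ≥ 1, *band i* consists of the levels i−K,…,i−1.

Let U_i ⊆ H be the graph built on N_i. The *i-marks* are o and the marks of all events of level at least i. Every other vertex of U_i has degree two in U_i. So the i-marks cut U_i into paths, called *i-segments*. Let G_i be the multigraph whose vertices are the i-marks and whose edges are the i-segments.

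Fix a band i. Call the vertices and edges of U_i *old*. The old graph and the cores of this band can all be viewed as subgraphs of G_{i−K}. Every non-old vertex or edge of U_{i−K} lies in new(q) for exactly one event q of the band.

An event of the band *depends* on each earlier event of the band whose core meets its own. A set of events is *closed* if it contains everything its members depend on.

**Lemma 8.** Let V be the union of the cores of a closed set.

(a) If q is an event of the band and V meets new(q), then q is in the set.

(b) Each component of V meets U_i in a nonempty connected subgraph.

*Proof.* A core meeting new(q) belongs to q or to a later event, which then depends on q. This gives (a).

For (b), delete the sets new(q) from the component in reverse order of insertion. If the component meets new(q), it contains core(q), which is still intact when the turn of q comes. At that moment new(q) attaches to the rest only at Y(q). By (4), the deletion leaves a nonempty connected graph. What finally remains is the intersection with U_i. ∎

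The *walls* of the band are the hyperplanes on which some coordinate lies in 2^i(ξ+Wℤ). The *wall events* form the smallest closed set containing every event p of the band within 7As(p) of a wall.

A *cluster* Γ is a component of the union of the cores of the other events of the band. It meets no wall. Let Γ⁺ be the union of the cores in the closure of its events. This adds only wall cores. The graph Γ⁺ is connected, and by (5) it has diameter ≲ W2^i.

By Lemma 8, old(Γ) := Γ⁺∩U_i is nonempty and connected. Call Γ a *junction* if old(Γ) contains an i-mark. Otherwise old(Γ) is a subpath of the interior of one i-segment.

Let Z_i consist of the edges of all wall cores and the edges of old(Γ) for all junctions Γ. Let Z = ⋃Z_i.

**Lemma 9.** There are W,K = ε^{−O(1)} for which the expected length of Z is at most εT.

*Proof.* In this proof, the factors hidden by ≲ do not depend on W or K.

By (5), a wall event is within distance ≲ 2^i of a wall. So each event is a wall event with probability ≲ 1/W, and wall cores have expected total length ≲ T/W.

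Consider the junctions containing a given i-mark. Each of their old edges is part of an edge e of the graph on N_i. Either e itself was an edge of one of the cores, or e was subdivided during the band. In both cases |e| ≲ 2^i. Both ends of e are therefore within ≲ W2^i of the mark. By separation, these edges have total length ≲ W^{2d}2^i.

If U_i has edges, every i-mark, including o, is a mark of an event p with s(p) ≥ 2^i. The expected sum of 2^i over stages with 2^i ≤ s(p) is at most 2s(p)/K. By Lemma 7, junctions contribute ≲ W^{2d}T/K. Choose W first and then K. ∎

Give an edge e of H the weight w(e) = 0 if e ∈ Z, and w(e) = |e| otherwise. Let T_w be the minimum weight of a closed walk through all vertices of H. An optimal walk needs each edge at most twice. So Lemmas 6 and 9 give
$$\mathbb E\,|T_w-T|=O(\varepsilon)T.\tag{7}$$

### 5.3 Gadgets

Give each edge of H the table (−w(e), 0, w(e)). The resulting optimum is T_w − w(H).

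We reduce this graph stage by stage. The invariant is that every edge σ of G_i has a normalized w(σ)-tame table. At the lowest stage U_i = H, and (6) supplies these tables.

Suppose G_{i−K} has its tables. Its edges in Z_i have zero tables, by the invariant. We now work in G_{i−K}.

**Bases.** The *base* of a cluster Γ is the shortest subpath of old(Γ) containing all edges of old(Γ) outside Z_i. If there are no such edges, as for a junction, the base is the lexicographically first vertex of old(Γ).

Different bases are edge-disjoint. Otherwise, the first edge of their intersection is an end edge of one of them, and so lies outside Z_i. That edge would belong to both clusters.

**Reattaching edges.** Call a vertex or edge *private* if it is neither old nor in a wall core. Each private edge belongs to one cluster. All edges at a private vertex are private edges of one cluster.

Let x be a non-private end of a private edge of Γ. We claim that a path of Z_i-edges in Γ⁺ joins x to the base.

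If x is old, then x ∈ old(Γ), and the claim follows from the definition of the base. Otherwise x ∈ new(q) for some q. By Lemma 8(a), q is a wall event in the closure of the events of Γ. The cores in the closure of {q} are wall cores, and their union is connected. By Lemma 8(b) it reaches old(Γ). This proves the claim.

Move each such end x to the first base vertex that it can reach in this way. Then discard the non-old vertices and edges of the wall cores. This does not change the optimum, because the graphs before and after become identical when Z_i is contracted. Here we use Lemma 8(b): every component of the union of wall cores has a nonempty connected old part.

**Reducing.** The *gadget* g of Γ consists of its base and its reattached private edges. It is connected. We define its *increment* inc(g) as follows.

- If the base is one vertex, let inc(g) be the optimum of g, and remove g.
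- After these removals, every other gadget meets the rest only at the ends of its base. This holds because bases are edge-disjoint and their inner vertices have old degree two. Let F be the table of g. Put inc(g) = F(1), and replace g by one edge with table f_g = F − F(1).

Each i-segment is now a path of normalized tame tables. Combining them by (6) gives G_i and restores the invariant.

The last graph is the single vertex o. Therefore
$$T_w=w(H)+\sum_g \mathrm{inc}(g).\tag{8}$$

Let w(g) be the total weight of the segments forming g. The gadgets of a band use disjoint sets of segments from cores of that band. Hence
$$|\mathrm{inc}(g)|\le w(g),\qquad \|f_g\|_\infty\le w(g),\qquad \sum_g w(g)\lesssim T.\tag{9}$$

Define the *parts* of a segment recursively. At the lowest stage, they are its edges in H. The parts of a higher i-segment σ are the two-terminal gadgets of band i based in σ, together with the parts of those (i−K)-segments of σ that lie in no base.

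The table of σ is given by (6), applied to its parts. Regarding an edge of H as its own base, the bases of the parts partition σ.

The *children* of a gadget g are the gadgets that are parts of edges of g. Each segment is used at most once in the reduction, so this makes the gadgets a forest.

### 5.4 Truncation

Put f_g^0 = 0. For t ≥ 1, define f_g^t and inc^t(g) by the same computation as f_g and inc(g), but with the tables f^{t−1} for the children of g. The zero table is tame, so the bounds (9) still hold. Define
$$\Psi(X)=w(H)+\frac1D\sum_{t=1}^D\sum_g\mathrm{inc}^t(g).\tag{10}$$

**Lemma 10.** For some D = ε^{−O(1)}, we have E|Ψ(X) − T| = O(ε)T.

*Proof.* Fix a residue b mod D. Evaluate the forest from the leaves up. At each gadget of depth congruent to b, record its increment and then reset its normalized table to zero. The increment recorded at any gadget g is inc^t(g), where t ∈ {1,…,D} and depth(g)+t ≡ b.

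Add to each gadget's table the sum of the increments recorded in its subtree. Adding a constant to an input table adds the same constant to the output. So these shifted tables obey the same recursion without normalization, and the value at a root is the sum of the increments in its tree.

Each entry in this recursion is a minimum of sums that use every input once. Errors in the maximum norm therefore at most add. A reset at g introduces error at most w(g). So the sum of the recorded increments differs from Σinc(g) by at most the total weight of the gadgets of depth congruent to b.

Averaging over b and using (8) gives |Ψ(X) − T_w| ≤ Σ_g w(g)/D. Now apply (7) and (9). ∎

## 6. Estimating the formula

### 6.1 Locality

An *object* is an edge of H or a gadget. The home of an edge is the home of its later endpoint. The home of a gadget is the home of the earliest event of its cluster. Write ℓ(g) for the side of the home of an object g.

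Separation and the diameter bound on Γ⁺ give the following facts.

- A cell is home to O_ε(1) objects, and a gadget has O_ε(1) edges.
- An object g has length O_ε(ℓ(g)) and lies within O_ε(ℓ(g)) of its home.
- The base of a part g has length at least 2^{−K}ℓ(g).

Since the bases of parts are edge-disjoint, every edge σ of a gadget g satisfies
$$\sum_{g'\text{ part of }\sigma}\ell(g')=O_\varepsilon(\ell(g)).\tag{11}$$

Let ρ = O_ε(1) be sufficiently large. Two cells are *neighbours* if their sides differ by a factor at most ρ and their distance is at most ρ times the larger side.

The *view* of Q consists of the cells in Q₀ that are neighbours of Q or of an ancestor of Q in Q₀. A view is closed under taking ancestors in Q₀. To *know* a cell is to know whether it meets X and, if so, its representative.

**Lemma 11.** Given a and ξ, knowing the view of Q determines the objects with home Q. It also determines the weight of each such edge, the graph of each such gadget, and the gadget edge, if any, of which each is a part.

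*Proof.* For a constant C = O_ε(1), call Q′ *relevant* if ℓ(Q′) ≥ ℓ(Q)/C and dist(Q,Q′) ≤ Cℓ(Q′). By (5), for large ρ the view contains the relevant cells and every cell influencing one through a chain. Running the construction on the view therefore reproduces all relevant decisions. We check that these suffice when C is large.

An edge created at Q has length between ℓ(Q) and Aℓ(Q). A point p that subdivides it, or whose core contains it, has s(p) ≥ ℓ(Q)/(8A) and is within O(As(p)) of it. So we can tell which of these edges are in H, and only bands with 2^i ≥ ℓ(Q)/(8A) matter.

In such a band, dependency chains and the graphs Γ⁺ have diameter O_ε(2^i). The wall events, clusters, Z_i-edges and gadgets within O_ε(2^i) of Q are thus determined by two things: the decisions of level at least i−K within O_ε(2^i) of Q, and the marks in that region.

A mark of an event q is within 3As(q) of q. The core of q is determined by the decisions made up to its insertion within O(As(q)) of q. All these decisions are relevant.

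The sequence of subdivisions that produced an edge is also determined, since each subdividing point p is within O(As(p)) of that edge. So we can tell which gadgets contain a given base. An edge of H is a part of an edge of the lowest gadget containing it. A two-terminal gadget is a part of an edge of the lowest gadget, among higher bands, containing its base. ∎

### 6.2 Sampling

Call X *B-sparse* if M_X(Q) ≤ Bℓ(Q) for every Q ⊆ Q₀. We sample by fractal percolation.

A *trial* gives every cell a fair bit. The bits are pairwise independent within a level and independent between levels, so a trial needs O(L²) random bits. A cell Q ⊆ Q₁ *survives from* Q₁ if every cell Q′ with Q ⊆ Q′ ⊊ Q₁ has bit 1. This has probability ℓ(Q)/ℓ(Q₁).

**Lemma 12.** Let X be B-sparse. Let v be a function on the cells Q ⊆ Q₁ meeting X, with |v(Q)| ≤ Cℓ(Q). The values of v on the survivors of O(C²B²L²/η²) independent trials estimate Σv(Q) within ηℓ(Q₁), with high probability.

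*Proof.* In one trial, the sum of v(Q)ℓ(Q₁)/ℓ(Q) over the survivors is unbiased. Two cells Q,Q′ with lowest common ancestor Q″ both survive with probability ℓ(Q)ℓ(Q′)/(ℓ(Q₁)ℓ(Q″)). So the second moment is at most
$$C^2\ell(Q_1)\sum_{Q''\subseteq Q_1}\frac{M_X(Q'')^2}{\ell(Q'')}\le C^2\ell(Q_1)\,BL\,M_X(Q_1)\le C^2B^2L\,\ell(Q_1)^2.$$
Take a median of means. ∎

Take independent families 1,…,D+1, each of n trials. We define estimates of f_g^t and inc^t(g) for all gadgets, by induction on t. Only a few of them will actually be computed. The estimate of f_g^0 is zero.

For t ≥ 1, cover the homes of all parts of edges of g by O_ε(1) disjoint *start cells* in the view of its home. We can take all cells in Q₀ of side min(C′ℓ(g), ℓ(Q₀)) within distance C′ℓ(g) of the home, for a suitable power of two C′ = O_ε(1).

For each edge σ of g, give its gadget parts their estimated tables f^{t−1}, and give its other parts their exact tables. Run family t from the start cells. Estimate the sum in (6) by Lemma 12. Estimate the maximum in (6) by the maximum over parts whose homes survive, or by 0 if none do. Then solve g by exhaustive search.

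Finally, substitute the estimated increments into (10) and group the terms by home. Estimate their sum by Lemma 12, running family D+1 from Q₀. Let Ψ̃(X) be the result, replaced by 0 if it is negative.

**Lemma 13.** Let X be B-sparse. For some n = O_ε(B²L²), with high probability |Ψ̃(X) − Ψ(X)| ≤ ε(T+ℓ(Q₀)).

*Proof.* Let e_t be the largest error in f_g^t or inc^t(g), divided by ℓ(g), over all g. Then e₀ = 0. Condition on the families before t, and suppose e_{t−1} ≤ 1. The values being summed are then fixed and satisfy Lemma 12 with C = O_ε(1).

Take n = O_ε(B²L²/η²). With high probability, every sum for every gadget g has sampling error O_ε(ηℓ(g)). By (11), the inherited error is O_ε(e_{t−1}ℓ(g)).

Also with high probability, the home of every part g′ with ℓ(g′) ≥ ηℓ(g) survives in some trial. By tameness, the other parts affect the maximum by O_ε(ηℓ(g)).

A gadget has O_ε(1) edges. So e_t ≤ C₁(e_{t−1}+η), where C₁ = O_ε(1) does not depend on η. Hence e_t ≤ (2C₁)^Dη for all t ≤ D.

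Lemma 7 gives Σℓ(g) ≲ T over all gadgets. A suitable η with 1/η = O_ε(1) thus keeps every e_t below 1 and makes the total inherited error in (10) at most εT. The last sampling step adds at most εℓ(Q₀). ∎

## 7. Proof of Theorem 1

### 7.1 Splitting into sparse instances

Now let T = TSP(P), θ = ε/L and B = θ^{−d−1}. Assume (1) and the guarantee of Lemma 4(a). Consider only nonempty cells inside R.

A cell Q is *dense* if M̃(Q) > Bℓ(Q). Since M(Q) ≤ 2ℓ(Q)^d, dense cells have side at least 1/θ. Also
$$\sum_{Q\text{ dense}}\ell(Q)\le \frac{2L\,M(R)}{B}=O(L^2T/B).\tag{12}$$

A *top* is a non-dense cell that equals R or has a dense parent. The sides of the tops sum to O(T), by (1) and (12). The *holes* of a top are its maximal dense subcells.

For a top Q₀, obtain X(Q₀) from P∩Q₀ by keeping only rep(Q) in each hole Q. This set is B-sparse: a cell that is not inside a hole is not dense, and a cell inside a hole contains at most one point.

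All representatives come from one total order. So a cell that is not strictly inside a hole still contains its representative in X(Q₀). Consequently, the payloads of a cell and of its ancestors in Q₀ let us know that cell for the instance X(Q₀).

**Lemma 14.** Except with probability 0.01, Σ_{tops} TSP(X(Q₀)) = (1±O(ε))T.

*Proof.* Take optimal tours of all the sets X(Q₀). Join the representative of each dense cell to those of its children by doubled edges. The result is connected, has even degrees and covers P. By (12), T ≤ ΣTSP(X(Q₀)) + O(ε)T.

For the converse, fix an optimal tour γ before the random shift. Let Q ≠ R be a top or a hole, of side ℓ. Let y(Q) be the length of γ within θℓ of ∂Q.

We construct a connected graph J(Q) containing rep(Q) and γ∩∂Q. Take a spanning tree of a grid of spacing θℓ in Q, and attach rep(Q). Add each maximal arc of γ in the θℓ-neighbourhood of ∂Q that touches ∂Q, and attach it to the grid at cost O(θℓ). Such an arc has length at least θℓ unless it is all of γ. So J(Q) has length O(θ^{1−d}ℓ + y(Q)).

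By (12), the terms θ^{1−d}ℓ sum to O(ε²)T. For each side ℓ with 1/(2θ) ≤ ℓ ≤ Δ, a fixed point of γ is within θℓ of a cell boundary with probability O(θ). So the sum of y(Q) over all cells of these sides has expectation O(θL)T. Except with probability 0.01, the graphs J(Q) have total length O(ε)T.

Fix a top Q₀. Reroute each excursion of γ into a hole Q through J(Q). If Q₀ ≠ R, reroute each excursion outside Q₀ through J(Q₀). This is possible because γ lies in R and in no smaller cell.

Add two copies of each of these graphs J. Then remove pairs of parallel copies until each of their edges is used once or twice. We obtain a connected graph with even degrees that covers X(Q₀). Its length is at most that of γ in Q₀ outside the holes, plus twice that of these graphs J.

These regions are disjoint for different tops, and each J(Q) is used once. Summing over tops proves the lemma. ∎

Put v(Q₀) = Ψ̃(X(Q₀)) for tops, and v = 0 for all other cells. By Lemmas 10, 13 and 14 and Markov's inequality, Σv = (1±O(ε))T except with probability 0.03.

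Each cell contributes O_ε(ℓ(Q)) to (10), and TSP(X(Q₀)) = O(Bℓ(Q₀)). So v(Q₀) = O_ε(Bℓ(Q₀)) whenever the conclusion of Lemma 13 holds. By Lemma 5, with n₀ = O_ε(BL), it suffices to compute v on the seeds.

### 7.2 The sketch

We define the cells to be recorded before the stream starts. Only cells of side at most 2Δ are used.

Let 𝒮_{D+1} consist of the seeds and their parents. For t = D+1,…,1, let 𝒮_{t−1} consist of all neighbours of all cells that survive from a cell of 𝒮_t in some trial of family t. A cell survives from itself and is its own neighbour, so 𝒮_t ⊆ 𝒮_{t−1}.

The sketch is Lemma 4(b) applied to 𝒮₀, together with the sketches that find R and M̃(R).

**The sketch suffices.** A seed's payload and its parent's payload tell us whether it is a top. Fix a seed Q₀ that is a top. Call a cell *t-ready* if it and all its ancestors in Q₀ belong to 𝒮_t. We know every ready cell for the instance X(Q₀).

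If Q survives in family t from a t-ready cell, so do all the cells between the two. Hence every cell in the view of Q is (t−1)-ready.

Lemma 11 and induction on t now show the following. If every cell in the view of the home of g is t-ready, we can compute the estimates of f_g^t and inc^t(g). Finally, Q₀ is (D+1)-ready. So the views of its survivors in family D+1 are t-ready for every t ≤ D, and we can compute v(Q₀).

**The sketch is small.** Suppose Pr[Q ∈ 𝒮_t] ≤ π_t ℓ(Q)/μ for every cell Q. This holds initially with π_{D+1} = O(n₀).

Family t is independent of 𝒮_t. A union bound over n trials and at most L ancestors shows that Q survives from a cell of 𝒮_t with probability at most nLπ_t ℓ(Q)/μ. A cell has O_ε(1) neighbours, each at most ρ times as large. So we may take π_{t−1} = O_ε(nL)π_t.

Since μ ≥ M(R), the expected number of nonempty cells in 𝒮₀ is at most
$$L+\pi_0\le L+O(n_0)\big(O_\varepsilon(nL)\big)^{D+1}=L^{(1/\varepsilon)^{O(1)}}.$$
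The term L counts the ancestors of R. Take m in Lemma 4(b) to be 100 times this bound. All failure probabilities together are below 1/3.

**Time.** Membership in 𝒮₀ is decided by a recursion of depth D+1 and branching O_ε(nL). The query examines polylogarithmically many cells and solves gadgets of size O_ε(1). The geometric tests are constant-size algebraic comparisons and can be made exactly. Computing lengths to O_ε(L) bits adds negligible error. So, for fixed ε, updates and the query take polylogarithmic time. This proves Theorem 1. ∎

## References

- [ANOY] A. Andoni, A. Nikolov, K. Onak, G. Yaroslavtsev. Parallel algorithms for geometric graph problems. STOC 2014. arXiv:1401.0042.
- [Aro] S. Arora. Polynomial time approximation schemes for Euclidean traveling salesman and other geometric problems. J. ACM, 1998.
- [BD] A. Borchers, D.-Z. Du. The k-Steiner ratio in graphs. SIAM J. Comput., 1997.
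- [BGK] Y. Bartal, L.-A. Gottlieb, R. Krauthgamer. The traveling salesman problem: low-dimensionality implies a polynomial time approximation scheme. SIAM J. Comput., 2016.
- [BGM] P. Bose, J. Gudmundsson, P. Morin. Ordered theta graphs. Comput. Geom., 2004.
- [CJKV] A. Czumaj, S. H.-C. Jiang, R. Krauthgamer, P. Veselý. Streaming algorithms for geometric Steiner forest. ICALP 2022. arXiv:2011.04324.
- [CRT] B. Chazelle, R. Rubinfeld, L. Trevisan. Approximating the minimum spanning tree weight in sublinear time. SIAM J. Comput., 2005.
- [DS] G. David, S. Semmes. Singular integrals and rectifiable sets in ℝⁿ. Astérisque 193, 1991.
- [FIS] G. Frahling, P. Indyk, C. Sohler. Sampling in dynamic data streams and applications. Int. J. Comput. Geom. Appl., 2008.
- [Ind] P. Indyk. Algorithms for dynamic geometric problems over data streams. STOC 2004.
- [Jon] P. W. Jones. Rectifiable sets and the traveling salesman problem. Invent. Math., 1990.
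- [Kle] P. N. Klein. A linear-time approximation scheme for TSP in undirected planar graphs with edge-weights. SIAM J. Comput., 2008.
- [KNW] D. Kane, J. Nelson, D. Woodruff. An optimal algorithm for the distinct elements problem. PODS 2010.
- [Mit] J. S. B. Mitchell. Guillotine subdivisions approximate polygonal subdivisions. SIAM J. Comput., 1999.
- [Oki] K. Okikiolu. Characterization of subsets of rectifiable curves in ℝⁿ. J. London Math. Soc., 1992.
- [RS] S. Rao, W. Smith. Approximating geometrical graphs via "spanners" and "banyans". STOC 1998.
- [Soh] C. Sohler. Problem 52: TSP in the streaming model. Open Problems in Sublinear Algorithms, sublinear.info/52.
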